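\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\sn}[2]{\|#1\|_{S_{#2}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\Crude}{\mathsf{Crude}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}
\title{Schatten Norms in Row-Order Streams:\\ Near-Linear Space Without Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}
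\maketitle

\begin{abstract}
Small-space streaming algorithms for the Schatten $p$-norm have so far required $p$ to be an even integer, a structured input, or a polynomially large approximation factor. For every other $p$, including the nuclear norm, one pass over a turnstile stream is now known to need nearly quadratic space.

We show that near-linear space suffices for every $p\ge1$ and every matrix when the rows arrive one at a time, provided that their order is random if $p<2$. For an $n\times d$ matrix with $n\le\poly(d)$ and fixed $\eps$, we $(1\pm\eps)$-approximate the nuclear norm in $\tO(d)$ space and $d^{o(1)}$ passes over a single random order. The algorithm recovers the whole spectrum to relative $\ell_1$-error $\eps$. For $1<p<2$, polylogarithmically many passes suffice. For every real $p>2$ the order may be adversarial, constantly many passes suffice, and one pass gives a constant-factor approximation. As an application, we approximate the nuclear norm of an arbitrary sparse matrix in time $\nnz(A)^{1+o(1)}$.
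\end{abstract}

\section{Introduction}

The singular values of a data matrix tell us how many directions matter in the data, and how much each one matters. They are usually summarized by Schatten norms. If $A\in\R^{n\times d}$ has singular values $\sigma_1\ge\dots\ge\sigma_d\ge0$, its Schatten $p$-norm for $p\ge1$ is
\[
\sn Ap=\Big(\sum_j\sigma_j^p\Big)^{1/p}.
\]
The cases $p=1,2,\infty$ are the nuclear, Frobenius and spectral norms. The nuclear norm is the standard convex substitute for rank, and it has been the main test case for matrix streaming since the work of Li, Nguyen and Woodruff~\cite{LNW14}.

A matrix that does not fit in memory is read as a stream. A \emph{turnstile} stream consists of additive updates to individual entries. A \emph{row-order} stream lists the rows one after another, as a scan of a file of records would. We say that the rows come in \emph{random order} if they were permuted uniformly once, before the first pass. The matrix is still worst-case, and all passes see the same order.

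Storing $A^\top A$ solves the problem with $d^2$ words. Much less is enough when $p$ is even, because $\sn Ap^p$ is then a polynomial in the entries. Braverman, Krauthgamer, Krishnan and Sinoff~\cite{BKKS20} showed that for even $p$ and matrices with sparse rows and columns, a few passes in row-order remove the dependence on the dimension altogether. Their methods reach other spectral functions only when the spectrum lies in a known bounded interval. For general matrices, Yang~\cite{Yan26} recently proved that every non-even $p$ needs $d^2/\polylog d$ bits in one turnstile pass. This leaves the following question.
\begin{quote}
Does reading a matrix by rows make it possible to approximate its nuclear norm, and its other Schatten norms, with few passes and about the memory of a single row?
\end{quote}
We show that it does, in random order for $1\le p\le2$ and in every order for $p>2$. We assume nothing about sparsity, coherence or conditioning.

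\subsection{Main Results}

Entries are integers bounded by $\poly(nd)$. The notation $\tO$ hides powers of $\log(nd/\eps)$, and a subscript $p$ allows constants to depend on $p$. We write
\[
\Phi_1=\exp\Big(O\big(\sqrt{\log(d/\eps)\log\log(d/\eps)}\big)\Big)=(d/\eps)^{o(1)},
\qquad \Phi_p=1\ \text{ for }p>1 .
\]

\paragraph{The Nuclear Norm and the Spectrum.}
Our main theorem is proved in Section~\ref{sec:main}. The probability is over the order and the coins of the algorithm.

\begin{theorem}\label{thm:main}
For every $p\in[1,2]$ there is an algorithm that, given $\eps\in(0,\frac12]$ and the rows of an $n\times d$ matrix $A$ in random order, makes $\tO_p(\eps^{-2}\Phi_p)$ passes, uses $\tO_p(\eps^{-2}d)$ bits, and outputs $\tilde\sigma_1\ge\dots\ge\tilde\sigma_d\ge0$ such that, with probability at least $2/3$,
\[
\sum_j|\tilde\sigma_j^p-\sigma_j^p|\le\eps\sn Ap^p .
\]
In particular, it $(1\pm\eps)$-approximates $\sn Ap^p$.
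\end{theorem}

To our knowledge, no earlier algorithm approximates the nuclear norm within any constant factor using $d^{1+o(1)}$ space and $d^{o(1)}$ passes, even in random order.

\paragraph{Arbitrary Order.}
For $p>2$, a different method needs no randomness in the order, and its number of passes does not depend on the dimensions. The proof is in Section~\ref{sec:accurate}.

\begin{theorem}\label{thm:large}
For every real $p>2$ there is an algorithm that, given $\eps\in(0,\frac12]$ and the rows of an $n\times d$ matrix $A$ in arbitrary order, makes $O_p(\eps^{-3}\log(1/\eps))$ passes, uses $\tO_p(\eps^{-3}d)$ bits, and $(1\pm\eps)$-approximates $\sn Ap^p$ with probability at least $2/3$.
\end{theorem}

Table~\ref{tbl} compares our bounds with earlier ones.

\begin{table}[t]
\centering
\caption{Approximating the Schatten $p$-norm of a $d\times d$ matrix, for fixed $p$ and $\eps$.}\label{tbl}
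\small
\begin{tabular}{|l|l|l|l|l|l|}
\hline
Which $p$ & Stream & Factor & Passes & Bits & Ref.\\\hline\hline
not even & turnstile & $O(1)$ & $1$ & $\ge d^2/\polylog d$ & \cite{Yan26}\\
$1$ & turnstile & $\alpha$ & $1$ & $\tO(d^2/\alpha^4)$ & \cite{LW17}\\
even, $\ge4$ & rows, $k$-sparse $A$ & $1\pm\eps$ & $O(1)$ & $\tO(k^{3p/2-3})$ & \cite{BKKS20}\\\hline
$1$ & rows, random order & $1\pm\eps$ & $d^{o(1)}$ & $\tO(d)$ & Thm.~\ref{thm:main}\\
$1$ & rows, random order & $d^{o(1)}$ & $1$ & $\tO(d)$ & Thm.~\ref{thm:one}\\
$(1,2)$ & rows, random order & $1\pm\eps$ & $\polylog d$ & $\tO(d)$ & Thm.~\ref{thm:main}\\
$(1,2)$ & rows, random order & $\polylog d$ & $1$ & $\tO(d)$ & Thm.~\ref{thm:one}\\
$(2,\infty)$ & rows, any order & $1\pm\eps$ & $O(1)$ & $\tO(d)$ & Thm.~\ref{thm:large}\\
$(2,\infty)$ & rows, any order & $O(1)$ & $1$ & $\tO(d)$ & Thm.~\ref{thm:one}\\\hline
\end{tabular}
\end{table}

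\subsection{Extensions of Main Results}

\paragraph{Extension I: One Pass.}
Both methods work in a single pass, with a larger approximation factor. An $\alpha$-approximation of $x$ is a number in $[x/\alpha,x]$.

\begin{theorem}\label{thm:one}
One pass and $\tO_p(d)$ bits suffice to compute an $\alpha$-approximation of $\sn Ap$ with probability at least $2/3$, in each of the following cases.
\begin{enumerate}
\item[(a)] $1\le p\le2$, the order is random, $n$ is known, and $\alpha=\tO_p(\Phi_p)$, evaluated at $\eps=\frac12$.
\item[(b)] $2<p<\infty$, the order is arbitrary, and $\alpha=O\big(p\sqrt{p/(p-2)}\big)$. For $p=\infty$ one can take $\alpha=O(\log d)$.
\end{enumerate}
\end{theorem}

For the nuclear norm, part (a) lowers the factor attainable in $\tO(d)$ space from $d^{1/4}$~\cite{LW17} to $d^{o(1)}$. Together with~\cite{Yan26}, part (b) gives a nearly quadratic separation between one-pass row-order and turnstile streams for every non-even $p>2$.

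\paragraph{Extension II: Running Time.}
The algorithms also give new bounds outside the streaming model. Let $\nnz(A)$ be the number of non-zero entries of $A$.

\begin{theorem}\label{thm:time}
For every real $p\ge1$, one can $(1\pm\eps)$-approximate $\sn Ap^p$ with probability at least $2/3$ in time $\tO_p(\nnz(A)\,\Phi_p\poly(1/\eps))$. For $p\le2$, the spectrum estimate of Theorem~\ref{thm:main} is computed in the same time.
\end{theorem}

For fixed $\eps$, the nuclear norm thus takes time $\nnz(A)^{1+o(1)}$. The best earlier bounds known to us are $\tO(\nnz(A)d^{1/3}+d^{3/2}\sqrt k)$ for square matrices with uniformly sparse rows of at most $k$ entries~\cite{MNSUW18}, and $\tO(\nnz(A)+d^2)$~\cite{DS25}.

\subsection{Technical Overview}

\paragraph{Random Order.}
Eigenvalues of $A^\top A$ above $\lambda$ can be counted by solving linear systems in $A^\top A+\lambda I$. For the nuclear norm, these systems may have condition number about $d^2$, so we cannot spend a pass on each iteration.

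We use a chain of regularizers $\lambda,B\lambda,B^2\lambda,\dots$. A system at one level reduces to about $\sqrt B$ systems at the next. At level $i$ the effective dimension is at most $\sn Ap^p/(B^i\lambda)^{p/2}$, so the number of rows needed to represent the matrix drops by $B^{p/2}$ per level. This pays for the branching when $p\ge1$, and the nuclear norm is the borderline case.

We can neither store a sample of rows nor return to it. The only cheap sample is a \emph{window}, the next stretch of the stream, and this causes two difficulties. First, a window is a uniform sample, so it misses rows of high leverage. We therefore lower the weights of such rows. Halving these weights at the same moment as $\lambda$ keeps the leverage bounds valid at all levels at once, and changes so few rows that the spectrum hardly moves. Second, every iteration sees a different window, and accelerated iterations are sensitive to such changes. Our recursion uses windows only in a correction step, which restores the same accuracy at every level.

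\paragraph{Arbitrary Order.}
Let $T$ be the lower triangular half of $AA^\top$. Forward substitution applies $F_s=T(sI+T)^{-1}$ to a vector while the rows go by, with one $d$-dimensional vector of state. Copies of this filter can be chained within a pass. An energy identity shows that $F_s^k$ retains the eigenvectors of $AA^\top$ with eigenvalue above $4ks$. Matsaev's theorem on triangular truncation, which is available exactly when $p>2$, limits what else it retains. This gives a constant factor. To reach $1\pm\eps$, we use the filter to cap the large eigenvalues of $A^\top A$, after which polynomials of constant degree suffice.

\subsection{Previous and Related Work}

For even $p$, sketches of dimension $O(d^{2-4/p})$ were given in~\cite{LNW14}. Multi-pass and row-order algorithms appear in~\cite{BCKLWY18}, and algorithms for sparse matrices in~\cite{LW16,BKKS20}. For other $p$, truly subquadratic sketches are known with polynomial approximation factors~\cite{LW17,LLWZ22}. The lack of row-order algorithms for $p<2$ is noted in~\cite{KS21}. The related task of finding a top eigenvector in small space, given a spectral gap, is studied in~\cite{PX24,KW24}.

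\paragraph{Techniques.}
Several of our ingredients are borrowed. Musco et al.~\cite{MNSUW18} estimate spectral histograms through ridge regression. Recursive preconditioning is familiar from Laplacian solvers~\cite{ST14}. Derezi\'nski and Sidford~\cite{DS25} apply it to a chain of regularized sketches, which they keep in memory, and theirs is the closest work to our solver. Nested iterations for objectives with several scales appear in~\cite{KMSSVY22}. Cohen et al.~\cite{CLMMPS15} showed that reweighting a few rows makes uniform sampling effective, and estimating leverage scores along a sequence of coarser matrices goes back to~\cite{LMP13}. The triangular part of a Gram matrix was used to estimate moments from independent samples in~\cite{KV17}, and to analyze Kaczmarz's method in~\cite{OZ15}.

\paragraph{Lower Bounds.}
In adversarial row-order, one pass needs $d^{1-g(\eps)}$ bits for non-even $p$, where $g(\eps)\to0$ as $\eps\to0$. Constantly many passes need $\Omega(d^{1-4/p})$ bits for even $p\ge4$~\cite{BCKLWY18}. We prove no new lower bounds. In particular, we leave open whether random order is necessary for $1\le p<2$, and whether $\Phi_1$ can be made polylogarithmic.

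\section{Notation and Preliminaries}

The rows of $A$ are $a_1,\dots,a_n$, viewed as column vectors. We assume $A\ne0$ and $d\ge3$. We write $\|\cdot\|$ for the Euclidean and spectral norms, and set
\[
q=p/2,\qquad Z=\sn Ap^p=\tr(A^\top A)^q,\qquad r=\min(n,d),\qquad L=\lceil C\log(nd/\eps)\rceil .
\]
Here and below, $C$ and $c$ denote sufficiently large and sufficiently small positive constants. For $H\succ0$ let $\|x\|_H=(x^\top Hx)^{1/2}$. We call $x$ an \emph{$\eta$-solution} of $Hx=b$ if $\|x-H^{-1}b\|_H\le\eta\|H^{-1}b\|_H$. Algorithms are described in exact arithmetic, and Appendix~\ref{app} deals with rounding. We use four known results.

\begin{fact}[Trace estimation~\cite{AT11}]\label{f:trace}
Let $M\succeq0$, let $g$ be a standard Gaussian vector, and let $0<\eps\le\frac12$. The average of $m$ independent copies of $g^\top Mg$ lies in $(1\pm\eps)\tr M$ with probability at least $1-2e^{-c\eps^2m}$.
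\end{fact}

\begin{fact}[Matrix Bernstein without replacement~\cite{Tro12,GN10}]\label{f:bern}
Let $X_1,\dots,X_n$ be $d\times d$ matrices with $0\preceq X_t\preceq\tau I$ and $\sum_tX_t\preceq I$. If $W$ is a uniform $m$-subset of $[n]$ and $0<\zeta\le1$, then
\[
\Pr\Big[\Big\|\frac nm\sum_{t\in W}X_t-\sum_tX_t\Big\|>\zeta\Big]\le2d\,e^{-c\zeta^2m/(\tau n)} .
\]
\end{fact}

\begin{fact}[Approximating a step; see~\cite{EY07}]\label{f:step}
For $0\le y<y+\gamma\le1$ and $0<\delta\le\frac12$, there is a polynomial $\varphi:[0,1]\to[0,1]$ of degree $O(\gamma^{-1}\log(1/\delta))$ with $\varphi\ge1-\delta$ on $[0,y]$ and $\varphi\le\delta$ on $[y+\gamma,1]$.
\end{fact}

\begin{theorem}[Matsaev; see {\cite[Chapter III]{GK70}}]\label{t:mat}
Let $G$ be real symmetric, and let $T$ be the lower triangular matrix with $T+T^\top=G$. For $1<q<\infty$,
\[
\sn Tq\le\beta_q\sn Gq,\qquad \beta_q=Cq^2/(q-1).
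\]
\end{theorem}

\section{An Estimator for the Spectrum for $1\le p\le2$}\label{sec:est}

This section describes the estimator without reference to the stream. Here and in Section~\ref{sec:impl} we have $q\in[\frac12,1]$, so $\|A\|_F^p\le Z$.

\subsection{Preliminaries}

Given $B\ge2$, put
\[
D=\lceil C\sqrt B\ln B\rceil,\qquad \eta=1/(200D^8).
\]
For $p>1$, let $B$ be a constant, depending on $p$, with $2D\le B^q$. For $p=1$, let $\ln B=\sqrt{\ln(d/\eps)\ln\ln(d/\eps)}$.

There are three more parameters: a bound $U\ge\|A\|_F^2$, a leverage budget $\theta\ge1/n$, and a range $\kappa\ge1$. They must satisfy
\begin{equation}\label{eq:par}
\kappa^q\le\min(2\theta n,\ d/\eps).
\end{equation}
Except in Section~\ref{sec:onerandom}, we take
\begin{equation}\label{eq:choice}
U=\|A\|_F^2,\qquad\theta=L^2/\eps,\qquad\kappa^q=r/\eps .
\end{equation}

The estimator works in \emph{rounds} $j=0,\dots,J$. Round $j$ has scale $\lambda_j=2^{-j}U\max(1,L/\theta)$, and $J$ is the first index with $\lambda_J\le U/\kappa$. Each round has \emph{levels} $i=0,\dots,h$, where $h=\lceil\log_B(2\kappa/\eta)\rceil$. Both $J+1$ and $h$ are at most $L$.

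In a round with scale $\lambda$, the rows have weights $w_t\in(0,1]$. Define
\[
H=\sum_tw_ta_ta_t^\top,\qquad H_i=H+B^i\lambda I,\qquad\theta_i=\theta B^{-qi},\qquad
\ell(a)=\sum_{i<h}\frac{a^\top H_i^{-1}a}{\theta_i}.
\]
We call $w_t\ell(a_t)$ the \emph{score} of row $t$. A row of score $O(1)$ has leverage $O(\theta_i)$ with respect to $H_i$, for all $i<h$ simultaneously.

\subsection{The Estimator}

Algorithm~\ref{alg:est} estimates the counting function $N(u)=\#\{k:\sigma_k^2>u\}$ on the grid $V=\{Ue^{-\eps l}:l\ge0\}\cap[U/\kappa,U]$.

Assign $v\in V$ to the round with $\lambda/2<v\le\lambda$. The numbers $\lambda/(e^\eps v+\lambda)$ and $\lambda/(v+\lambda)$ are $\Omega(\eps)$ apart. Let $\varphi_v$ be the polynomial of Fact~\ref{f:step} for this gap and $\delta=\eps/(2d)$. Its degree is $O(L/\eps)$.

\begin{algorithm}[H]
\caption{Reweighting the Rows and Counting Eigenvalues}\label{alg:est}
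\begin{algorithmic}[1]
\State $w_t\gets1$ for all $t$
\For{$j=0,\dots,J$, with $\lambda=\lambda_j$}
\State for each $v$ assigned to this round, find $Y_v\in(1\pm\eps)\tr\varphi_v(\lambda H_0^{-1})$\label{l:count}
\State find a function $\tilde\ell$ with $\frac12\ell(a_t)\le\tilde\ell(a_t)\le2\ell(a_t)$ for all $t$\label{l:score}
\State halve $w_t$ for every row with $w_t\tilde\ell(a_t)>1$\label{l:halve}
\EndFor
\end{algorithmic}
\end{algorithm}

Let $\tilde N(u)=Y_v$ for $u\in(e^{-\eps}v,v]$ and $v\in V$, and let $\tilde N(u)=0$ elsewhere. Let $N^*(u)$ be the integer in $[0,d]$ nearest to $\tilde N(u)$. Let $\nu$ be the measure on $(0,\infty)$ with $\nu((0,u])=u^q$. The output is given by
\[
\tilde\sigma_k^p=\nu\{u:N^*(u)\ge k\}.
\]

\subsection{The Reweighting Lemma}

Let $E_j=\sum_tw_t\tilde\ell(a_t)$, computed in round $j$ before halving, and let $K_j=\sum_{j'<j}E_{j'}$.

\begin{lemma}\label{lem:weights}
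In every round $j$ the following hold.
\begin{enumerate}
\item[(i)] Every score is at most $4$.
\item[(ii)] $E_j\le2LZ/(\theta\lambda_j^q)$ and $K_j\le5LZ/(\theta\lambda_j^q)$.
\item[(iii)] $A^\top A-H$ is positive semidefinite and has rank at most $K_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\theta_iB^i\ge\theta$, the scores in round $0$ are at most $hU/(\theta\lambda_0)\le1$. Between rounds, $\lambda$ is halved and each weight is at worst halved. The new matrices therefore satisfy $H_i^{\rm new}\succeq H_i/2$, and so $\ell^{\rm new}\le2\ell$. If a row is halved, its score does not increase. If it is not halved, its score was at most $2$ and is now at most $4$.

(ii) For $x\ge0$ and $\mu>0$ we have $x/(x+\mu)\le(x/\mu)^q$. Since $H\preceq A^\top A$, this gives $\tr(HH_i^{-1})\le Z/(B^i\lambda_j)^q$. Hence
\[
E_j\le2\sum_{i<h}\frac{\tr(HH_i^{-1})}{\theta_i}\le\frac{2hZ}{\theta\lambda_j^q}.
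\]
The bound on $K_j$ follows by summing a geometric series with ratio $2^{-q}\le2^{-1/2}$.

(iii) At most $E_{j'}$ rows are halved in round $j'$, so at most $K_j$ weights differ from $1$.
\end{proof}

\subsection{Analyzing the Estimator}

\begin{lemma}\label{lem:est}
With the parameters~\eqref{eq:choice}, the output satisfies $\sum_k|\tilde\sigma_k^p-\sigma_k^p|=O(\eps Z)$.
\end{lemma}

\begin{proof}
We have $\sigma_k^p=\nu\{u:N(u)\ge k\}$, and $N$ takes integer values in $[0,d]$. The error is therefore at most $\int|N^*-N|\,d\nu\le2\int|\tilde N-N|\,d\nu$.

By Lemma~\ref{lem:weights}(iii), in round $j$ the number of eigenvalues of $H$ above any $u$ lies between $N(u)-K_j$ and $N(u)$. If $v$ is assigned to round $j$, the choice of $\varphi_v$ gives
\[
(1-2\eps)N(e^\eps v)-K_j\le Y_v\le(1+\eps)N(v)+\eps .
\]
So for $u\in(e^{-\eps}v,v]$,
\[
|\tilde N(u)-N(u)|\le\big(N(u)-N(e^{2\eps}u)\big)+2\eps N(u)+\eps+K_j .
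\]
We integrate the four terms over all these intervals. Since $\int N\,d\nu=Z$, the first two contribute at most $(1-e^{-2\eps q})Z+2\eps Z$. The third contributes at most $\eps U^q\le\eps Z$. The intervals of round $j$ lie in $(0,\lambda_j]$, so the fourth contributes at most $\sum_jK_j\lambda_j^q\le5L^2Z/\theta=5\eps Z$.

The intervals cover $[U/\kappa,U]$, and $N$ vanishes above $U$. The uncovered part contributes at most $r(U/\kappa)^q\le\eps Z$.
\end{proof}

\section{Implementing the Estimator: Random-Order Streams}\label{sec:impl}

We view consecutive passes as a cyclic tape, so reading $m$ rows takes at most $m/n+1$ passes. A \emph{window} is a set of consecutive rows on this tape.

\subsection{Windows}

Fix a round. For a set $W$ of rows and a level $i<h$, let
\[
H_i^W=\frac n{|W|}\sum_{t\in W}w_ta_ta_t^\top+B^i\lambda I,\qquad
m_i=\min\big\{n,\lceil C\eta^{-2}L\theta_in\rceil\big\}.
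\]
Call $W$ \emph{good for level $i$} if $\|H_i^{-1/2}(H_i^W-H_i)H_i^{-1/2}\|\le\eta/4$. A vector can be multiplied by $H_i^W$ while $W$ is being read.

\begin{lemma}\label{lem:window}
Fix weights under which every score is at most $16$. For $m_i\le m\le n$, a uniform set of $m$ rows is good for level $i$ with probability at least $1-e^{-L}$.
\end{lemma}

\begin{proof}
This is trivial if $m=n$. Otherwise, apply Fact~\ref{f:bern} to $X_t=w_tH_i^{-1/2}a_ta_t^\top H_i^{-1/2}$, with $\tau=16\theta_i$ and $\zeta=\eta/4$.
\end{proof}

\subsection{A Solver That Only Reads Forward}

Let $\rho\in(0,1)$ satisfy $2\rho/(1+\rho^2)=1-1/B$. Then $(1-\rho)^2\ge1/B$.

\begin{algorithm}[H]
\caption{Solving $H_ix=b$ from Consecutive Windows}\label{alg:solve}
\begin{algorithmic}[1]
\Statex $\Solve_h(b)$: \textbf{return} $b/(B^h\lambda)$
\Statex
\Statex $\Solve_i(b)$, for $i<h$:
\State $x_1\gets\Crude_i(b)$
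\State read the next $m_i$ rows $W$ and compute $b'\gets b-H_i^Wx_1$
\State \textbf{return} $x_1+\Crude_i(b')$
\Statex
\Statex $\Crude_i(b)$:
\State $y_{-1}\gets0$, \ $y_0\gets\Solve_{i+1}(b)$
\For{$l=0,\dots,D-2$}
\State $y_{l+1}\gets2B^{i+1}\lambda\cdot\Solve_{i+1}(y_l)-y_{l-1}$
\EndFor
\State \textbf{return} $(1+\rho^2)\sum_{l=0}^{D-1}\rho^ly_l$
\end{algorithmic}
\end{algorithm}

For a given tape and starting position, $\Solve_i$ is a linear map. The rows it reads do not depend on $b$, so many right-hand sides can be handled together. It keeps $O(1)$ vectors per level.

\begin{lemma}\label{lem:solve}
If every window it reads is good for its level, then $\Solve_i(b)$ is an $\eta$-solution of $H_ix=b$, for every $b$.
\end{lemma}

\begin{proof}
We use downward induction on $i$. At level $h$ the relative error is at most $\|H\|/(B^h\lambda)\le\eta$, because $\|H\|\le U$ and $\lambda\ge U/(2\kappa)$. Now let $i<h$.

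\emph{The crude step.} Let $R=B^{i+1}\lambda H_{i+1}^{-1}$. Its spectrum lies in $[0,1]$, and $H_i=H_{i+1}(I-(1-1/B)R)$. Let $P_l$ be the Chebyshev polynomials of the second kind. They satisfy $P_{-1}=0$, $P_0=1$ and $P_{l+1}(x)=2xP_l(x)-P_{l-1}(x)$. On $[-1,1]$ they also satisfy $|P_l|\le l+1$ and $\sum_l\rho^lP_l(x)=(1-2\rho x+\rho^2)^{-1}$. With $y=H_{i+1}^{-1}b$, it follows that
\[
H_i^{-1}b=(1+\rho^2)\sum_{l\ge0}\rho^lP_l(R)y .
\]
Write $|\cdot|$ for $\|\cdot\|_{H_{i+1}}$, and scale $b$ so that $|y|=1$. Since $R$ commutes with $H_{i+1}$, the operator $P_l(R)$ has norm at most $l+1$ with respect to $|\cdot|$.

By the induction hypothesis, $|y_0-y|\le\eta$ and $y_{l+1}=2Ry_l-y_{l-1}+e_l$, where $|e_l|\le2\eta|Ry_l|\le2\eta|y_l|$. Solving the recurrence gives
\[
y_l=P_l(R)y_0+\sum_{k<l}P_{l-1-k}(R)e_k .
\]
Suppose that $l<D$ and that $|y_k|\le2D$ for all $k<l$. Then
\[
|y_l-P_l(R)y|\le D\eta+\tfrac12D^2\cdot4D\eta\le3D^3\eta,
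\]
and in particular $|y_l|\le2D$. So this bound holds for all $l<D$. By the choice of $D$, the terms with $l\ge D$ contribute at most
\[
2\sum_{l\ge D}(l+1)\rho^l\le2(D+1)Be^{-D/\sqrt B}\le D^4\eta .
\]
Hence $|\Crude_i(b)-H_i^{-1}b|\le7D^4\eta\le\sqrt\eta/2$. Since $H_i\preceq H_{i+1}$, we have $\|\cdot\|_{H_i}\le|\cdot|$ and $\|H_i^{-1}b\|_{H_i}\ge|y|$. Thus $\Crude_i(b)$ is a $(\sqrt\eta/2)$-solution of $H_ix=b$.

\emph{The correction step.} Now measure vectors in $\|\cdot\|_{H_i}$, and scale $b$ so that $x=H_i^{-1}b$ has norm $1$. Then $H_i^{-1}b'=x-x_1+f$, where $f=H_i^{-1}(H_i-H_i^W)x_1$. The window is good and $x_1$ has norm at most $1.1$, so $f$ has norm at most $0.3\eta$. The error of the output is $f+(\Crude_i(b')-H_i^{-1}b')$. Its norm is at most
\[
0.3\eta+\frac{\sqrt\eta}2\Big(\frac{\sqrt\eta}2+0.3\eta\Big)\le\eta .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cost}
There is $\Gamma=\tO_p(\Phi_p)$, depending only on $p,n,d,\eps$, such that under~\eqref{eq:par} each call to $\Solve_i$ reads at most $\Gamma\theta n$ rows.
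\end{lemma}

\begin{proof}
For $i<h$ we have $B^i\le2\kappa/\eta$, so~\eqref{eq:par} gives $\theta_in\ge\eta/4$. The ceiling in $m_i$ is therefore harmless, and $m_i=O(\eta^{-2}L\theta_in)$. A call at level $i$ reads $m_i$ rows itself and makes $2D$ calls at level $i+1$. The total is at most
\[
\sum_{i<h}(2D)^im_i=O(\eta^{-2}L\theta n)\sum_{i<h}(2D/B^q)^i .
\]
For $p>1$, the last sum is at most $L$ and $\eta$ is a constant. For $p=1$, we have $\eta^{-2}=B^{O(1)}$, $2D/B^q=O(\ln B)$ and $h=O(1+\log_B(d/\eps))$. Our choice of $B$ makes both $B^{O(1)}$ and $(O(\ln B))^h$ of the form $\Phi_1$.
\end{proof}

\subsection{The Multi-Pass Algorithm}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first pass finds $n$ and $U$. We then run Algorithm~\ref{alg:est} as follows.

\emph{Linear systems.} Starting from $x=0$, we iterate $x\gets x+\Solve_i(b-H_ix)$, computing $H_ix$ exactly by reading $n$ rows. If all windows are good, each iteration multiplies the error by at most $\eta$. After $O(L)$ iterations we have an $e^{-3L}$-solution. This takes $O(L\Gamma\theta)$ passes.

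\emph{Line~\ref{l:count}.} We apply Fact~\ref{f:trace} with $O(L/\eps^2)$ Gaussian vectors $g$. We expand each $\varphi_v$ in the Chebyshev basis of $[0,1]$, where its coefficients are at most $2$ in absolute value. One three-term recurrence per vector then yields all the numbers $g^\top\varphi_v(\lambda H_0^{-1})g$ of the round. It uses $O(L/\eps)$ successive systems, and it magnifies their errors by only $\poly(L/\eps)$. The resulting additive error in $Y_v$ is below $\eps$, which does not affect the bound of Lemma~\ref{lem:est}.

\emph{Line~\ref{l:score}.} With fresh standard Gaussians $g_{i,t}\in\R$ and $g_i'\in\R^d$, we compute
\begin{equation}\label{eq:z}
b_i=\sum_t\sqrt{w_t}\,g_{i,t}a_t+\sqrt{B^i\lambda}\,g_i',\qquad
z=\sum_{i<h}\theta_i^{-1/2}H_i^{-1}b_i .
\end{equation}
The covariance of $b_i$ is $H_i$, so $\langle a,z\rangle$ is a centered Gaussian of variance $\ell(a)$. We store $CL$ independent copies of $z$, and let $\tilde\ell(a)$ be the average of $\langle a,z\rangle^2$. For each row, this is within a factor $2$ of $\ell(a)$ with probability at least $1-e^{-L}$.

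\emph{Line~\ref{l:halve}.} The weights are not stored. When a row arrives, we recover its weight by repeating the tests of all earlier rounds with the stored vectors $z$.

\emph{Why the windows are good.} The weights are computed from the same order that supplies the windows, so Lemma~\ref{lem:window} does not apply directly. We compare with an \emph{ideal} run, which uses the same Gaussians but solves all systems exactly. The $g_{i,t}$ are independent and identically distributed, so we may index them by the rows of $A$ instead of by stream positions. The ideal weights are then independent of the order.

With probability at least $0.99$, all ideal estimates $\tilde\ell$ are within a factor $2$, and then Lemma~\ref{lem:weights} applies to the ideal weights. Each fixed window is a uniform set of rows. We apply Lemma~\ref{lem:window} and take a union bound over at most $nL^2$ choices of starting position, level and round. With probability at least $0.98$ in total, every window of length $m_i$ is good for level $i$ in every ideal round.

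We next show by induction on the rounds that the actual weights equal the ideal ones. Suppose they agree at the start of a round. Then every system in that round is solved to accuracy $e^{-3L}$. The variables $\|H_i^{-1}b_i\|_{H_i}^2$ are $\chi^2_d$, so with probability at least $0.99$ they are $O(dL)$ throughout the ideal run. Also $w_ta_t^\top H_i^{-1}a_t\le4\theta_i$. By Cauchy--Schwarz, each $\sqrt{w_t}\langle a_t,z\rangle$ has magnitude $O(h\sqrt{dL})$ and is computed with error $O(e^{-3L}h\sqrt{dL})$. Hence $w_t\tilde\ell(a_t)$ is within $e^{-L}$ of its ideal value.

Given the earlier ideal rounds, that ideal value is a fixed multiple of a $\chi^2_{CL}$ variable. The logarithm of such a variable has density $O(\sqrt L)$. So the ideal value is within $e^{-L}$ of the threshold $1$ with probability $O(\sqrt Le^{-L})$. With probability at least $0.99$ this happens for no row and no round, and then the two runs make the same decisions.

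The trace estimates all succeed with probability at least $0.99$. Lemma~\ref{lem:est} now gives the accuracy, after dividing $\eps$ by a constant.

\emph{Resources.} There are at most $L$ rounds, each with $O(L/\eps)$ successive batches of systems. The number of passes is $O(L^3\Gamma\theta/\eps)=\tO_p(\eps^{-2}\Phi_p)$. At any time we hold $O(L^2/\eps^2)$ vectors in $\R^d$.
\end{proof}

\subsection{One Pass}\label{sec:onerandom}

We now make $\theta$ so small that all rounds fit into the first twentieth of the stream. Reweighting may then change the spectrum substantially. However, the sums $E_j$ measure that change, so they can serve as the estimate.

\begin{proof}[Proof of Theorem~\ref{thm:one}(a)]
Take $\eps=\frac12$, $\theta=1/(CL^2\Gamma)$ and $\kappa^q=\theta r$. If $\theta r<1$, then $\|A\|_F$ is already a $(1/\theta)$-approximation, so assume $\theta r\ge1$. We try in parallel all $O(L)$ relevant powers of two as $U$. At the end we keep the run with $\|A\|_F^2\le U<2\|A\|_F^2$.

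Each round reads the next $n'=\lfloor n/(20L)\rfloor$ rows. Let $S_j$ be the set of rows still unread at the start of round $j$. In that round, $H$, $\ell$ and $m_i$ are defined for the matrix formed by $S_j$. Since $|S_j|\ge n/2$, condition~\eqref{eq:par} holds for this matrix. Given the history, its weights are fixed and its order is uniform.

We skip line~\ref{l:count}. In~\eqref{eq:z}, we draw $b_i$ with covariance $H_i^W$ from a window of $m_i$ rows, and we replace $H_i^{-1}b_i$ by $\Solve_i(b_i)$. Over all levels this reads at most $2h\Gamma\theta n\le n'$ rows.

We claim that, with probability at least $0.99$, in every round $j$ all scores in $S_j$ are at most $4(1-1/L)^{-j}\le16$ and $\tilde\ell$ is accurate within a factor $2$. Assume the bound on the scores in round $j$. By Lemma~\ref{lem:window}, except with probability $O(nLe^{-L})$, all windows used in the round are good, and the entire set of $n'$ rows read in it is good for every level.

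Fix such an order. By Lemma~\ref{lem:solve}, $\Solve_i$ is a linear map $X$ with $\|H_i^{1/2}XH_i^{1/2}-I\|\le\eta$. So $Xb_i$ is Gaussian with covariance between $(1-4\eta)H_i^{-1}$ and $(1+4\eta)H_i^{-1}$. Thus $\tilde\ell$ is accurate for all rows, except with probability $ne^{-L}$.

The rows read in the round contribute at most $(2n'/|S_j|)H_i\preceq H_i/L$ to $H$. Hence $H'=\sum_{t\in S_{j+1}}w_ta_ta_t^\top$ satisfies
\begin{equation}\label{eq:rest}
H'+B^i\lambda_jI\succeq(1-1/L)H_i\qquad\text{for all }i<h .
\end{equation}
The proof of Lemma~\ref{lem:weights}(i) now applies with an extra factor $(1-1/L)^{-1}$. This proves the claim.

Redefine $E_j$ as the sum of the round-$j$ values $w_t\tilde\ell(a_t)$ over $t\in S_{j+1}$, and define $K_j$ from these as before. The algorithm accumulates $E_j$ during the rest of the pass, and computes
\[
Y=U^q/\theta+\sum_j\lambda_j^qE_j .
\]
The proof of Lemma~\ref{lem:weights}(ii) gives $Y=O(L^2Z/\theta)$.

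For the lower bound, let $A'$ be $A$ without the first $\lfloor n/20\rfloor$ rows of the stream. By~\eqref{eq:rest}, the number of eigenvalues of $H'$ above $\lambda_j$ is at most
\[
2\tr\big(H'(H'+\lambda_jI)^{-1}\big)\le4\tr(H'H_0^{-1})\le8\theta E_j\le E_j .
\]
All rows of $A'$ lie in $S_{j+1}$, and at most $K_j$ of them have weight below $1$. So $A'^\top A'$ has at most $K_j+E_j$ eigenvalues above $\lambda_j$. Therefore
\[
\sn{A'}p^p\le r\lambda_J^q+\sum_j(2\lambda_j)^q(K_j+E_j)=O(Y).
\]

It remains to compare $A'$ with $A$. Consider the first $20$ blocks of $\lfloor n/20\rfloor$ rows. Call a block bad if deleting it leaves a matrix of norm less than $\sn Ap/2$. Each block is contained in the complement of any other, so by the triangle inequality at most one block is bad. By symmetry, the first block is bad with probability at most $1/20$. Otherwise $Z\le4\sn{A'}p^p=O(Y)$. A suitable multiple of $Y^{1/p}$ is the required approximation.
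\end{proof}

\section{Arbitrary Row Order for $p>2$}

In this section $q>1$, and the rows are numbered in stream order. Let $G=AA^\top$, and let $T$ be the lower triangular matrix with $T+T^\top=G$. Write $\gamma_j=\sigma_j^2$ for the eigenvalues of $G$, and $\tau_j$ for the singular values of $T$. Theorem~\ref{t:mat} gives
\begin{equation}\label{eq:tau}
\sum_j\tau_j^q\le\beta_q^qZ .
\end{equation}
Since $A$ is a non-zero integer matrix, $Z\ge1$.

\subsection{A One-Pass Filter}

For $s>0$, define $F_s=T(sI+T)^{-1}=I-s(sI+T)^{-1}$. If $x_t$ is supplied together with $a_t$, then $y=(sI+T)^{-1}x$ is computed by
\begin{equation}\label{eq:filter}
y_t=\frac{x_t-\langle a_t,v_{t-1}\rangle}{s+\|a_t\|^2/2},\qquad v_t=v_{t-1}+y_ta_t,\qquad v_0=0 .
\end{equation}
The coordinate $(F_sx)_t=x_t-sy_t$ is available at once, and can be fed to another copy of the filter. Thus $\|F_s^kx\|^2$ can be computed in one pass with $k$ vectors in $\R^d$.

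Expanding $\|x\|^2=\|sy+Ty\|^2$ gives the energy identity
\begin{equation}\label{eq:energy}
\|x\|^2=s^2\|y\|^2+s\|A^\top y\|^2+\|F_sx\|^2 .
\end{equation}
In particular $\|F_s\|\le1$ and $\|(sI+T)^{-1}\|\le1/s$, so
\begin{equation}\label{eq:sv}
\sigma_j(F_s)\le\min(1,\tau_j/s).
\end{equation}

\begin{lemma}\label{lem:filter}
For every $s>0$ and every integer $k\ge1$,
\[
\tfrac14\,\#\{j:\gamma_j\ge4ks\}\ \le\ \|F_s^k\|_F^2\ \le\ \sum_j\min(1,\tau_j/s)^{2k}.
\]
\end{lemma}

\begin{proof}
The upper bound follows from H\"older's inequality $\|F_s^k\|_F\le\sn{F_s}{2k}^k$ and~\eqref{eq:sv}.

For the lower bound, \eqref{eq:energy} gives $\|A^\top(I-F_s)x\|^2\le s(\|x\|^2-\|F_sx\|^2)$ for all $x$. Write $I-F_s^k=\sum_{l<k}(I-F_s)F_s^l$. By Cauchy--Schwarz,
\[
\|A^\top(I-F_s^k)x\|^2\le ks\sum_{l<k}\big(\|F_s^lx\|^2-\|F_s^{l+1}x\|^2\big)\le ks\|x\|^2 .
\]
Hence $\|(I-F_s^k)^\top A\|\le\sqrt{ks}$. A unit eigenvector $e$ of $G$ with eigenvalue $\gamma\ge4ks$ equals $Av/\sqrt\gamma$ for a unit vector $v$. So $\|(I-F_s^k)^\top e\|\le\frac12$, and $\|(F_s^k)^\top e\|\ge\frac12$. Sum the squares over an orthonormal family of such eigenvectors.
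\end{proof}

\subsection{A Constant Factor in One Pass}

\begin{proof}[Proof of Theorem~\ref{thm:one}(b)]
Let $k=\lceil q\rceil$. Let $s$ range over the powers of two from $1/(16kd)$ up to an a priori bound on $\|A\|_F^2$, and put
\[
Q=\sum_ss^q\|F_s^k\|_F^2 .
\]
This is the expectation of $\sum_ss^q\|F_s^kx\|^2$ for a standard Gaussian $x\in\R^n$. We draw the coordinates of $x$ as the rows arrive. By Fact~\ref{f:trace}, $O(1)$ copies give an estimate in $(1\pm\frac12)Q$ with probability at least $2/3$.

Since $q\ge1$ and $2k-q\ge1$, we have $\sum_{s\in2^\Z}s^q\min(1,\tau/s)^{2k}\le4\tau^q$. Lemma~\ref{lem:filter} and~\eqref{eq:tau} give $Q\le4\beta_q^qZ$.

Conversely, each $\gamma_j\ge1/(2d)$ has a scale $s\in(\gamma_j/(8k),\gamma_j/(4k)]$. The smaller eigenvalues contribute at most $\frac12\le Z/2$ to $Z$. Lemma~\ref{lem:filter} therefore gives $Q\ge\frac18(8k)^{-q}Z$. Taking $p$-th roots, the approximation factor is $O(\sqrt{k\beta_q})=O(p\sqrt{p/(p-2)})$.

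If $p$ exceeds $p_0=2\lceil\log_2d\rceil$, including $p=\infty$, we run the algorithm for $p_0$ and use $\sn Ap\le\sn A{p_0}\le2\sn Ap$.
\end{proof}

\subsection{A $(1\pm\eps)$-Approximation}\label{sec:accurate}

Let $\Sigma=A^\top A$, and let
\[
M_s=\Big(I-\frac{a_na_n^\top}{s+\|a_n\|^2/2}\Big)\cdots\Big(I-\frac{a_1a_1^\top}{s+\|a_1\|^2/2}\Big).
\]
This is a damped Kaczmarz sweep. It can be applied to a vector in one pass, and $\|M_s\|\le1$ because every factor is a contraction. Taking $x=Ag$ in~\eqref{eq:filter} shows that $g-v_n=M_sg$. Since $v_n=A^\top y$, we obtain
\begin{equation}\label{eq:cap}
\Sigma_s:=s(I-M_s)=\Sigma-A^\top F_sA .
\end{equation}
The matrix $\Sigma_s$ need not be symmetric, but its norm is at most $2s$. We show that it can replace $\Sigma$ at scales well below $s$.

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Constants in this proof depend on $p$, and we may assume that $\eps$ is small. Let $k=\lfloor q/2\rfloor+1$, so that $q<2k\le2q$. Let $u$ range over $e^{\eps\Z}\cap[e^{-C_pL},e^{C_pL}]$. For a family $X=(X_u)$ of matrices, define the norm
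\[
\tn X=\Big(\eps\sum_uu^q\sn{X_u}{2k}^{2k}\Big)^{1/(2k)} .
\]

\emph{The target.} Let $R_u=\Sigma(uI+\Sigma)^{-1}$ and $c_p=\int_0^\infty u^{q-1}(1+u)^{-2k}\,du$. For $x>0$, the logarithm of $u^q(x/(u+x))^{2k}$ is $2k$-Lipschitz in $\ln u$. Comparing a sum with an integral gives
\[
\eps\sum_{u\in e^{\eps\Z}}u^q\Big(\frac x{u+x}\Big)^{2k}=(1\pm O(\eps))\,c_px^q .
\]
Both tails decay geometrically. So the estimate also holds for our finite range of $u$ whenever $\eps/d\le x\le\|A\|_F^2$. Eigenvalues below $\eps/d$ contribute at most $\eps\le\eps Z$ to $Z$. Since $R_u$ is symmetric,
\begin{equation}\label{eq:target}
\eps\sum_uu^q\|R_u^k\|_F^2=\tn R^{2k}=(1\pm O(\eps))\,c_pZ .
\end{equation}

\emph{Replacing $\Sigma$ by $\Sigma_s$.} Let $\delta=\eps^3$. For each $u$ take $s=u/\delta$, and set
\[
\tilde R_u=\Sigma_s(uI+\Sigma_s)^{-1}=(I-M_s)\big((1+\delta)I-M_s\big)^{-1}.
\]
Since $\|M_s\|\le1$, the matrix $u(uI+\Sigma_s)^{-1}=\delta((1+\delta)I-M_s)^{-1}$ is a contraction. By~\eqref{eq:cap},
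\[
R_u-\tilde R_u=u(uI+\Sigma_s)^{-1}-u(uI+\Sigma)^{-1}
=u(uI+\Sigma_s)^{-1}\cdot A^\top F_s\cdot A(uI+\Sigma)^{-1}.
\]
The first expression has norm at most $2$, and the last factor of the second has norm at most $u^{-1/2}$. Put $\mu_j=\max(\gamma_j,\tau_j)$. By Weyl's product inequality and~\eqref{eq:sv},
\[
\sigma_{2j-1}(A^\top F_s)\le\sigma_j(A)\,\sigma_j(F_s)\le\delta\mu_j^{3/2}/u .
\]
Consequently,
\[
\sigma_{2j}(R_u-\tilde R_u)\le\sigma_{2j-1}(R_u-\tilde R_u)\le2\min(1,\delta^{2/3}\mu_j/u)^{3/2}.
\]
Since $3k>q$, summing two geometric series gives $\eps\sum_uu^q\min(1,x/u)^{3k}=O(x^q)$. With~\eqref{eq:tau}, this yields
\[
\tn{R-\tilde R}^{2k}=O\Big(\delta^{2q/3}\sum_j\mu_j^q\Big)=O(\eps^{2q}Z).
\]
As $k\le q$, we conclude that $\tn{R-\tilde R}=O(\eps)\tn R$.

\emph{Passing to a polynomial.} Let $m=\lceil2\delta^{-1}\ln(1/\eps)\rceil$, and define
\[
\hat R_u=(I-M_s)\sum_{l=0}^{m-1}\frac{M_s^l}{(1+\delta)^{l+1}}=\tilde R_u\Big(I-\frac{M_s^m}{(1+\delta)^m}\Big).
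\]
Then $\tn{\hat R-\tilde R}\le\eps\tn{\tilde R}$, so $\tn{\hat R-R}=O(\eps)\tn R$. Telescope $\hat R_u^k-R_u^k$, and apply H\"older's inequality first to each matrix product and then to the sum over $u$. This gives
\[
\Big(\eps\sum_uu^q\|\hat R_u^k-R_u^k\|_F^2\Big)^{1/2}\le k\,\tn{\hat R-R}\max(\tn R,\tn{\hat R})^{k-1}=O(\eps)\tn R^k .
\]
By~\eqref{eq:target} and the triangle inequality, $\eps\sum_uu^q\|\hat R_u^k\|_F^2=(1\pm O(\eps))c_pZ$.

\emph{The algorithm.} We output the average of $c_p^{-1}\eps\sum_uu^q\|\hat R_u^kg\|^2$ over $O(\eps^{-2})$ standard Gaussian vectors $g\in\R^d$. Fact~\ref{f:trace} gives the accuracy, after dividing $\eps$ by a constant. The matrix $\hat R_u^k$ is a polynomial of degree $km$ in $M_s$, so it is applied in $km=O(\eps^{-3}\log(1/\eps))$ passes with $O(1)$ vectors. All $O(L/\eps)$ scales and all vectors $g$ share these passes.
\end{proof}

\section{Application: Almost-Linear Running Time}

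\begin{proof}[Proof of Theorem~\ref{thm:time}]
Delete the zero rows and columns, so that $n,d\le\nnz(A)$. For $p>2$, one application of $M_s$ costs $O(\nnz(A))$ operations, and the claim follows from Section~\ref{sec:accurate}.

For $p\le2$, shuffle the rows and simulate the algorithm of Theorem~\ref{thm:main}, storing the weights explicitly. Processing a row takes time proportional to its number of non-zero entries, for each right-hand side. The only obstacle is that $\Solve$ makes many recursive calls, each of which operates on vectors of length $d$.

The rows that a call to $\Solve_i$ will read, including those read by its subcalls, are known in advance. Let $\Omega$ be the union of their supports. The coordinates of $b$ outside $\Omega$ do not interact with any other coordinate. Each is multiplied by a scalar that depends only on the level and the round, and these $h+1$ scalars can be precomputed level by level. The caller therefore passes only the restriction of $b$ to $\Omega$, and scales its own remaining coordinates itself.

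Suppose that the rows read by a call have $e$ non-zero entries in total, counted with multiplicity. Its vectors then have length at most $e$. Outside its subcalls, it spends $\tO(De)$ time on vector operations, on finding the supports for its subcalls, and on restricting vectors to them. Calls at the same level read disjoint stretches of the unrolled tape. So the time per right-hand side is $\tO(hD)\cdot\nnz(A)$ times the number of passes. There are $\tO(\eps^{-2})$ right-hand sides at a time, and $D$ is absorbed into $O_p(\Phi_p)$. The total is $\tO_p(\eps^{-4}\Phi_p\nnz(A))$.
\end{proof}

\appendix
\section{Appendix: Finite Precision}\label{app}

Suppose that every operation, and every Gaussian sample, has additive error at most $\xi$. We check that $\log(1/\xi)=\tO_p(1)$ suffices.

\paragraph{Section~\ref{sec:impl}.}
The norms $\|\cdot\|_{H_i}$ are within a factor $e^{O_p(L)}$ of the Euclidean norm. When the windows are good, the recurrence in the proof of Lemma~\ref{lem:solve} shows that an error in the result of a subcall changes the result of its caller by at most $\poly(D)$ times as much, in these norms. The recursion has depth $h$ and $O((2D)^h)$ calls, and $\poly(D)^h=e^{O_p(L)}$. So $\Solve_i$ differs from its exact version by at most $e^{O_p(L)}\xi$, on inputs of magnitude $e^{O_p(L)}$.

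With $\xi=e^{-C_pL}$, this is far below the margins used in Section~\ref{sec:main}. In Section~\ref{sec:onerandom} it changes each tested value by at most $e^{-L}$. The halving rule tolerates this, since the same sampling gives $\tilde\ell$ within a factor $3/2$ after enlarging constants. The sums $E_j$ change by a negligible amount. A run with a wrong guess of $U$ is stopped if its numbers overflow.

\paragraph{The filter.}
In~\eqref{eq:filter}, the state $v_t$ is a contraction applied to $v_{t-1}$, plus a term depending on $x_t$. Errors in the state therefore only add up. The same holds along a chain of filters or sweeps, because $F_s$ and $M_s$ are contractions. The coefficients of $\hat R_u$, as a polynomial in $M_s$, have absolute sum at most $2$.

Each computed vector thus has error at most $e^{O_p(L)}\xi$. The weights $s^q$ and $u^q$ are at most $e^{O_p(L)}$, while $Z\ge1$, so $O_p(L)$ bits per number suffice. In Theorem~\ref{thm:one}(b), the weights are at most $e^{O(qL)}$ and $Q\ge\frac18(8k)^{-q}$, with $q=O(\log d)$. There $O(L^2)$ bits per number suffice for all $p$, including $p=\infty$.

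\end{document}
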